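\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ang}{\operatorname{ang}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{The Peano curve of the planar minimal spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eta_\delta$ be the Peano curve which separates the minimal spanning tree of the square or triangular lattice of mesh $\delta$ from its dual, parameterized by area. We prove that the laws of the curves $\eta_\delta$ are tight for locally uniform convergence. On the triangular lattice we deduce that $\eta_\delta$ converges as $\delta \to 0$ to a continuous space-filling curve, which is a measurable function of the continuum tree of Garban, Pete, and Schramm. This curve is to the minimal spanning tree what $\SLE_8$ is to the uniform spanning tree. Its modulus of continuity is $\sqrt{h \log(1/h)}$ up to constants. The main step is an analog of the ball-filling estimate which Ambrosio and Miller used to construct $\SLE_8$, proved here with percolation tools only.
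\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\setlength{\parskip}{0.2cm plus 1mm minus 1mm}

\section{Introduction}

The minimal spanning tree (MST) of a graph with i.i.d.\ continuous edge labels is the spanning tree of least total label. It is one of the two standard models of a random spanning tree, the other being the uniform spanning tree (UST). On a planar lattice its large scale structure is governed by near-critical percolation. Aizenman, Burchard, Newman, and Wilson \cite{abnw} showed that the rescaled MST has subsequential limits when it is viewed as the collection of its finite subtrees. Garban, Pete, and Schramm \cite{gps} proved that for a vertex-labeled version on the triangular lattice the limit is unique, and that it is invariant under translations, rotations, and scalings.

A planar spanning tree can also be described by a single path, its \emph{Peano curve}, which winds between the tree and its dual. The Peano curve of the UST converges to $\SLE_8$. This is a theorem of Lawler, Schramm, and Werner \cite{lsw}, and Holden and Sun \cite{hs} extended it to the whole plane with the area parameterization. A Peano curve has also been constructed for the geodesic tree of the directed landscape \cite{bb}. The purpose of this paper is to construct the corresponding curve for the MST. To our knowledge, not even the existence of subsequential limits was known before, with or without a time parameterization.

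Let us explain why this does not follow from the convergence of the tree. If a long branch of the tree runs at distance $o(1)$ from a long branch of the dual tree, then the Peano curve passes between them in time $o(1)$ and the limit has a jump. Regularity estimates for individual branches do not exclude this. For the UST it is excluded by Wilson's algorithm, which shows that macroscopic branches of the two trees keep apart \cite{schramm}. The MST has no analog of Wilson's algorithm, and its Peano curve has no simple domain Markov property. The authors of \cite{gps} also do not expect the limiting tree to be conformally invariant, so one cannot hope to identify the curve through a Brownian driving function.

We follow instead the strategy by which Ambrosio and Miller \cite{am} gave a continuum proof of the existence of $\SLE_8$. Building on \cite{ghm}, they showed that space-filling $\SLE_\kappa$ is exponentially unlikely to travel a given distance without filling a ball, uniformly as $\kappa \uparrow 8$. This makes the curves compact in the area parameterization, and the limit is identified afterwards. The important feature for us is that the two boundaries of the curve need not be kept apart everywhere. It is enough that they enclose a ball somewhere. Our first result is the corresponding compactness statement for the MST.

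Throughout, the lattice is either $\Z^2$ with edge labels or the triangular lattice $\TT$ with the vertex labels of \cite{gps}. We write $\eta_\delta \colon \R \to \CC$ for the Peano curve of the whole-plane MST at mesh $\delta$. It is parameterized by area and is next to the origin at time $0$. Precise definitions are in Section~\ref{sec:prelim}.

\begin{theorem}
\label{thm:tight}
On either lattice, the laws of $\eta_\delta$ for $\delta \in (0,1]$ are tight with respect to locally uniform convergence. Every limit $\eta$ along a sequence $\delta \to 0$ is a.s.\ a continuous curve from $\infty$ to $\infty$ which covers $\CC$ and satisfies $\Leb(\eta([s,t])) = t-s$ for all $s<t$. Each fixed point of $\CC$ is a.s.\ visited exactly once.
\end{theorem}

Let $\CT_\delta$ denote the set of paths of the rescaled tree. We will show that in the limit the order in which the curve visits three points can be read off from the windings of these paths. Since the order and the area parameterization determine the curve, we obtain our second result.

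\begin{theorem}
\label{thm:conv}
On $\TT$, the pair $(\CT_\delta,\eta_\delta)$ converges in law as $\delta \to 0$ to a pair $(\CT,\eta)$ in which $\eta$ is a measurable function of $\CT$. The curve $\eta$ has stationary increments, and $t \mapsto \lambda \eta(t/|\lambda|^2)$ has the same law as $\eta$ for every $\lambda \in \CC \setminus \{0\}$.

On $\Z^2$, the joint convergence and the measurability hold along every sequence $\delta \to 0$ for which $\CT_\delta$ converges in law.
\end{theorem}

The estimate behind Theorem~\ref{thm:tight} is sharp enough to give the regularity of the limit up to constants.

\begin{theorem}
\label{thm:modulus}
There are constants $0<c<C<\infty$ such that each limit $\eta$ in Theorem~\ref{thm:tight} a.s.\ satisfies, for every compact interval $I$ of positive length,
\[ c \leq \limsup_{h \downarrow 0} \sup_{\substack{s,t \in I \\ |t-s| \leq h}} \frac{|\eta(t)-\eta(s)|}{\sqrt{h \log(1/h)}} \leq C. \]
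\end{theorem}

In particular $\eta$ is locally H\"older continuous with every exponent below $1/2$, but not with exponent $1/2$. The same modulus was found for space-filling $\SLE$ by Holden and Yuan \cite{hy}.

In \cite{am} the balls come from bubbles which an auxiliary $\SLE$ cuts off in successive annuli, each time with uniformly positive conditional probability. Here the auxiliary curve is a critical percolation interface. We show that in most small boxes the long branches of the tree are open, and those of the dual tree are closed, at exactly the critical level. Wherever two such branches come close there is then an interface between them, and its bubbles are filled by the Peano curve. No critical exponent needs to be known, which is why the argument also works on $\Z^2$. We neither use nor prove that the branches of the two trees are disjoint in the limit.

\subsection*{Outline}

Section~\ref{sec:prelim} contains the definitions and the facts from percolation theory that we use. In Section~\ref{sec:branches} we compare branches with critical paths, and in Section~\ref{sec:ball} we show that the curve is likely to fill a ball when it crosses an annulus. Section~\ref{sec:tight} upgrades this to an exponential bound and deduces Theorem~\ref{thm:tight}. Theorems~\ref{thm:conv} and~\ref{thm:modulus} are proved in Sections~\ref{sec:unique} and~\ref{sec:modulus}.

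\section{Preliminaries}
\label{sec:prelim}

Unless a subscript $\delta$ is present, the lattice has edges of length $1$ and has a vertex at $0$.

\subsection{The minimal spanning tree}
\label{subsec:mst}

By a \emph{site} we mean an edge if the lattice is $\Z^2$ and a vertex if it is $\TT$. The sites $v$ carry independent labels $U_v$, uniform in $[0,1]$. On $\Z^2$ the edges are ordered by their labels. On $\TT$ we follow \cite{gps} and order the edges $xy$ lexicographically according to $(U_x \vee U_y, U_x \wedge U_y)$. The MST $T$ consists of the edges which are not the largest edge of any cycle.

It is standard that $T$ is a.s.\ a spanning tree with no bi-infinite path; see \cite{alex} and \cite[Section~1.1]{gps}. (On both lattices this also follows by applying the statements about tree paths in Lemma~\ref{lem:fence} to the MSTs of large boxes.) The edges dual to those not in $T$ therefore form a spanning tree $T^*$ of the dual lattice. We write $T[x,y]$ and $T^*[f,f']$ for the simple paths in these trees.

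A lattice path, in particular an edge, is \emph{$p$-open} if all of its sites have label at most $p$. A \emph{$p$-closed path} is, on $\TT$, a path of vertices with labels above $p$. On $\Z^2$ it is a dual path which crosses only edges with labels above $p$. When $p=1/2$ we say simply open and closed. We use two properties of the trees.
\begin{enumerate}
\item[(M1)] If $x$ and $y$ are joined by a $p$-open path, then $T[x,y]$ is $p$-open.
\item[(M2)] If a simple path $D$ in $T^*$ crosses the edge $e=xy$, then the cycle $T[x,y] \cup e$ separates the endpoints of $D$.
\end{enumerate}
The first is the minimax property of the MST. The second holds because $D$ crosses this cycle exactly once.

Consider the space of curves on the Riemann sphere modulo reparameterization, with the uniform spherical distance. Let $\CT_\delta$ be the closure in this space of the set of paths $\delta T[x,y]$. We view $\CT_\delta$ as a random compact set, with the Hausdorff distance. It is the two-leaf coordinate of the object considered in \cite{abnw,gps}. Thus the laws of $\CT_\delta$ have subsequential limits as $\delta \to 0$ \cite{abnw}. On $\TT$ they converge to a limit which is invariant under translations, rotations, and scalings \cite[Theorem~1.1]{gps}.

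\subsection{The Peano curve}

A \emph{corner} is a line segment $[x,f]$ from a vertex $x$ to the center $f$ of an incident face. The corners cut the plane into congruent rhombi, whose diagonals are an edge and its dual. Exactly one of the two diagonals belongs to $T \cup T^*$, and it cuts the rhombus into two triangles. All of these triangles have the same area $A_0$. Each triangle has two corners among its sides and each corner is a side of two triangles, so the triangles are arranged in chains.

If $[x,f]$ and $[x',f']$ are distinct corners, then together with $T[x,x']$ and $T^*[f,f']$ they form a Jordan curve. A chain can cross this curve only at the two corners, so the chain which enters through one of them leaves through the other. Hence there is a single bi-infinite chain, and its triangles between the two corners are exactly those enclosed by the Jordan curve.

List the corners along the chain as $c_i=[x_i,f_i]$ for $i \in \Z$, with $c_0$ a fixed corner at the origin and with $T$ on the left. The Peano curve $\eta_1$ is at the midpoint of $c_i$ at time $iA_0$ and is linear in between. We set $\eta_\delta(t) = \delta \eta_1(t/\delta^2)$. For distinct $i,j$ we let $\Omega_{ij}$ be the closed region bounded by
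\[ c_i, \qquad T[x_i,x_j], \qquad c_j, \qquad T^*[f_i,f_j]. \]
Its area $|j-i|A_0$ is the time that $\eta_1$ takes to travel between $c_i$ and $c_j$. Each of its points is within distance $1$ of this part of the curve.

\subsection{Percolation review}

We write $B(z,r)$ for the open disk, $A(z;r,R)$ for the closed annulus, and $S(z,r)=z+[-r,r]^2$. A \emph{crossing} of an annulus is a simple path in it which joins its boundary circles, up to lattice rounding. Let $\alpha(r,R)$ be the probability that $A(0;r,R)$ has four disjoint crossings which are alternately open and closed. We always take $r \geq 10$, put $\alpha(r,R)=1$ if $R \leq 2r$, and write $\alpha(R)=\alpha(10,R)$. For $m$ larger than a constant $m_0$ we let
\[ \tau_m = \frac{1}{m^2 \alpha(m)} \quad\text{and}\quad p_m^\pm = \frac12 \pm \tau_m. \]
Besides planar duality and the RSW, FKG, and BK inequalities \cite{grimmett}, we use the following facts. They hold on both lattices; see \cite{kesten,nolin} and the summary in \cite[Section~1]{gps}.
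\begin{enumerate}
\item[(P1)] We have $\alpha(r_1,r_3) \asymp \alpha(r_1,r_2)\alpha(r_2,r_3)$ for $r_1 \leq r_2 \leq r_3$. There is $\zeta \in (0,1)$ such that $\alpha(r,R) \geq c (r/R)^{2-\zeta}$.
\item[(P2)] For $10 \leq r$ and $2r \leq R \leq m$, the probability that $A(z;r,R)$ has four disjoint crossings which are alternately $p_m^-$-open and $p_m^-$-closed is at most $C\alpha(r,R)$.
\item[(P3)] For $n \geq m$, the probability that a $p_m^-$-open path or a $p_m^+$-closed path of diameter at least $n$ meets $B(z,m)$ is at most $Ce^{-cn/m}$.
\end{enumerate}
The last two facts combine Kesten's scaling relation, by which the correlation length at $p_m^\pm$ is comparable to $m$, with the standard estimates below and above the correlation length.

\subsection{Circuits}

A \emph{fence} is a triple of disjoint nested circuits $\Gamma_1,\Gamma_2,\Gamma_3$, listed from the inside out, such that $\Gamma_1$ and $\Gamma_3$ are open and $\Gamma_2$ is closed.

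\begin{lemma}
\label{lem:fence}
Suppose that $(\Gamma_1,\Gamma_2,\Gamma_3)$ is a fence.
\begin{enumerate}[(i)]
\item A simple path in $T$ or $T^*$ with both endpoints inside $\Gamma_1$ stays inside $\Gamma_3$. In particular, if $c_i$ and $c_j$ are inside $\Gamma_1$ then $\Omega_{ij}$ is inside $\Gamma_3$.
\item A simple path in $T$ with both endpoints outside $\Gamma_3$ stays outside $\Gamma_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a path in $T$ as in (i) meets $\Gamma_2$. It then meets $\Gamma_1$ both before and after doing so. By (M1) the part in between is open, so it cannot meet $\Gamma_2$, a contradiction. The same argument with $\Gamma_3$ in place of $\Gamma_1$ gives (ii).

Suppose that a path in $T^*$ as in (i) crosses an edge $e=xy$ of $\Gamma_3$. The cycle $T[x,y] \cup e$ is open by (M1), so it lies outside $\Gamma_2$. It therefore does not separate two points inside $\Gamma_2$, which contradicts (M2).
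\end{proof}

By RSW and FKG, for $10 \leq r \leq R$ and for every line segment $L$ of length $R$,
\begin{align}
\p[\text{some fence in } A(z;r,R) \text{ surrounds } z] &\geq 1-C(r/R)^c, \label{eqn:fence} \\
\p[\text{some fence in } \{ r/2 < \dist(\cdot,L) < r\} \text{ surrounds } L] &\geq e^{-CR/r}, \label{eqn:thin_fence}
\end{align}
where in \eqref{eqn:thin_fence} we require $r$ to exceed a fixed constant.

\subsection{A Peierls estimate}

We will use the following standard estimate at two different scales.

\begin{lemma}
\label{lem:peierls}
There are absolute constants $\theta,c,C>0$ for which the following holds. Let $n \geq 1$. Suppose that for each $y \in n\Z^2$ we are given an event of probability at least $1-\theta$ which is determined by the labels in $B(y,50n)$, and call $y$ good if it occurs. Let $z \in \CC$ and $R \geq n$. Then with probability at least $1-Ce^{-cR/n}$, every connected set which meets $B(z,R)$ and has diameter at least $R/10$ passes within distance $n$ of at least $cR/n$ good points whose mutual distances exceed $200n$.
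\end{lemma}

\begin{proof}
Consider the closed squares of side $n$ centered at the points of $n\Z^2$, and call two of them adjacent if they intersect. A set as in the statement meets every square of some self-avoiding path of $k=\lceil R/(100n) \rceil$ squares whose first square meets $B(z,R)$. There are at most $C(R/n)^2 8^k$ such paths. From each path select, by a deterministic rule, $k'=\lceil k/401^2 \rceil$ centers whose mutual distances exceed $200n$. Their events are independent, so the probability that at least half of them fail is at most $2^{k'}\theta^{k'/2}$. This is at most $(8e)^{-k}$ if $\theta$ is small, and a union bound completes the proof.
\end{proof}

\subsection*{Notation}

From now on $\theta$ is the constant of Lemma~\ref{lem:peierls}. The letters $c$ and $C$ denote positive constants which may change from line to line and which depend only on the lattice.

\section{Uniform estimates for branch behavior}
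\label{sec:branches}

A branch of diameter $n$ uses labels on both sides of $1/2$, in a window of width of order $\tau_n$. In this section we show that the window is invisible in most boxes of size $\ell$ much smaller than $n$.

Let $G_m(z;r,R)$ be the event that $A(z;r,R)$ has two vertex-disjoint $p_m^+$-open crossings which are not joined to each other by a $p_m^-$-open path in $A(z;r,R)$. This event is determined by the labels in the annulus, and it implies the same event for each concentric smaller annulus. The next lemma is a variant of the near-critical stability estimates of \cite[Lemma~6.3]{dsv} and \cite[Lemma~8.4]{gpsnc}, and the idea of proving it by a recursion is taken from the latter. We give a proof because on $\TT$ the closed arms implicit in $G_m$ may share sites with the open ones.

\begin{lemma}
\label{lem:stability}
There exist $c_0 \in (0,1)$ and $C$ such that $\p[G_m(z;r,R)] \leq C\alpha(r,R)$ whenever $m \geq m_0$, $z \in \CC$, and $10 \leq r \leq R \leq c_0 m$.
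\end{lemma}

\begin{proof}
Let $g(r,R)$ be the supremum of the probability over $z$. Call $v$ a \emph{window site} if $U_v \in (p_m^-,p_m^+]$. On $G_m(z;r,R)$, choose the two crossings so that their total number of window sites is minimal.

Let $v$ be a window site on one of them, say $Q$. We claim that the two parts of $Q$ on either side of $v$ are not joined by a $p_m^-$-open path in the annulus. Otherwise we could use this path to bypass $v$, and then erase loops. Every new vertex is joined to $Q$ by a $p_m^-$-open path. The new crossing would therefore still be disjoint from the other crossing and not joined to it, and it would have fewer window sites.

Assume that $R>16r$. If neither crossing has a window site in $A(z;4r,R/4)$, then two different $p_m^-$-open clusters of this annulus cross it. By duality, (P1), and (P2), this has probability at most $C\alpha(r,R)$. Otherwise one of the crossings has a window site $v$ with $d=|v-z| \in [4r,R/4]$. By the claim, $G_m(v;10,d/4)$ occurs. So do $G_m(z;r,d/2)$ and $G_m(z;2d,R)$. These three events and the label $U_v$ are independent, and hence
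\begin{equation}
\label{eqn:recursion}
g(r,R) \leq C_1 \alpha(r,R) + 2\tau_m \sum_{v \,:\, 4r \leq d \leq R/4} g(10,d/4)\, g(r,d/2)\, g(2d,R).
\end{equation}
We take $C_1$ large enough that \eqref{eqn:recursion} is trivially true when $R \leq 16r$.

We prove that $g \leq 2C_1\alpha$ by induction on $\lfloor \log_2 R \rfloor$ and, for a given value of it, on $\lfloor \log_2(R/r) \rfloor$. The induction hypothesis applies to all three factors in the sum. By (P1) we have
\begin{equation}
\label{eqn:window_count}
\sum_{v \,:\, 40 \leq |v-z| \leq R} \alpha(|v-z|/4) \leq CR^2\alpha(R) \quad\text{and}\quad \tau_m R^2 \alpha(R) \leq C(R/m)^\zeta .
\end{equation}
The last term in \eqref{eqn:recursion} is thus at most $C C_1^3 (R/m)^\zeta \alpha(r,R)$. This is at most $C_1\alpha(r,R)$ if $c_0$ is small enough.
\end{proof}

Call a site $v$ \emph{$(m,\ell)$-sensitive} if $U_v \in (p_m^-,p_m^+]$ and $G_m(v;10,\ell)$ occurs. By Lemma~\ref{lem:stability} and \eqref{eqn:window_count}, for $20 \leq \ell \leq c_0m$,
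\begin{equation}
\label{eqn:sensitive}
\p[B(y,21\ell) \text{ contains an $(m,\ell)$-sensitive site}] \leq C(\ell/m)^\zeta .
\end{equation}
Let $H_m(z,n)$ be the event that no $p_m^-$-open path and no $p_m^+$-closed path of diameter at least $n$ meets $B(z,15n)$. It is determined by the labels in $B(z,17n)$, and (P3) gives, for $n \geq m$,
\begin{equation}
\label{eqn:H}
\p[H_m(z,n)^c] \leq C(n/m)^2 e^{-cn/m}.
\end{equation}

\begin{lemma}
\label{lem:critical}
Let $20 \leq \ell \leq n/100$ and $B(y,22\ell) \subseteq B(z,10n)$. Suppose that $H_m(z,n)$ occurs and that $B(y,21\ell)$ contains no $(m,\ell)$-sensitive site. Let $P$ and $D$ be simple paths in $T$ and $T^*$, respectively, whose endpoints are at distance at least $7n/2$ from $B(y,22\ell)$. Then every edge of $P$ which meets $B(y,20\ell)$ is open, and $D$ crosses no open edge which meets $B(y,20\ell)$.
\end{lemma}

\begin{proof}
Let $v$ be a site of $P$ in $B(y,22\ell)$. On $H_m(z,n)$ the annulus $A(v;n,3n)$ has no $p_m^+$-closed crossing, so it contains a $p_m^+$-open circuit around $v$. The path $P$ meets this circuit before and after $v$. Thus $U_v \leq p_m^+$ by (M1).

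Suppose now that a site $v$ of $P$ in $B(y,21\ell)$ has $U_v>1/2$. Following $P$ from $v$ in both directions, we obtain two disjoint $p_m^+$-open crossings of $A(v;10,\ell)$. The tree path from one of them to the other passes through $v$, so by (M1) no $p_m^-$-open path joins them. Hence $v$ is sensitive, contrary to our assumption.

Finally, suppose that $D$ crosses an open edge $e=xx'$ which meets $B(y,20\ell)$. The cycle $\Gamma=T[x,x'] \cup e$ is open by (M1). By (M2) it surrounds an endpoint of $D$, so its diameter is at least $3n$. On $H_m(z,n)$ the path $T[x,x']$ is therefore not $p_m^-$-open, and by (M1) neither is $e$. So $e$ has a site $v$ with $U_v \in (p_m^-,1/2]$.

Follow $\Gamma$ from $e$ in both directions until it leaves $B(v,\ell)$. This gives two disjoint open crossings of $A(v;10,\ell)$. The tree path from one of them to the other goes the long way around $\Gamma$ and has diameter at least $n$. It is not $p_m^-$-open, so by (M1) no $p_m^-$-open path joins the two crossings. Again $v$ is sensitive, a contradiction.
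\end{proof}

\section{Uniform estimates for filling a ball}
\label{sec:ball}

In Section~\ref{subsec:bubbles} we show that critical percolation interfaces carry bubbles which no long simple path can enter. In Section~\ref{subsec:fill} we combine this with Lemma~\ref{lem:critical}. Only the statement of Lemma~\ref{lem:fill} is needed afterwards.

\subsection{Bubbles along critical interfaces}
\label{subsec:bubbles}

We represent percolation at level $1/2$ by the usual coloring of a tiling. On $\TT$ the tiles are the hexagons centered at the vertices, and a tile is black if its vertex is open and white otherwise. On $\Z^2$ we use the square-octagon tiling. The octagons centered at vertices are black, those centered at faces are white, and the square centered at an edge is black exactly when the edge is open.

On $\TT$ a dual path may run along the boundary of a black tile. For this reason we also count as white every point within distance $1/100$ of a white tile. With this convention, open paths are black, and dual paths which cross no open edge are white. The \emph{interfaces} are the disjoint simple curves which separate the two colors. They meet neither kind of path, and we orient them with black on the left.

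Let $\Pi(y,\ell)$ be the union of all simple paths which have both endpoints outside $S(y,12\ell)$ and which are either open lattice paths or dual paths crossing no open edge. The set $\Pi(y,\ell) \cap S(y,12\ell)$ is determined by the labels in $B(y,20\ell)$. The proof of the next lemma follows the scheme of \cite[Lemmas~4.1 and~4.3]{am} and \cite[Lemma~3.1]{ghm}, with RSW in place of $\SLE$ estimates.

\begin{lemma}
\label{lem:bubble}
There exist $a_0 \in (0,1)$ and $\ell_0 \geq 20$ such that for $\ell \geq \ell_0$ and $y \in \CC$ the following holds with probability at least $1-\theta/2$. Every oriented arc of an interface which goes from $S(y,2\ell)$ to $\partial S(y,10\ell)$ within $S(y,10\ell)$ lies in a component of $S(y,12\ell) \setminus \Pi(y,\ell)$ that contains a disk of radius $a_0\ell$.
\end{lemma}

\begin{proof}
We use coordinates in which $y=0$. An arc as in the statement contains a crossing of one of four rectangles, from its inner long side to its outer long side. We treat left to right crossings of $Q=[2\ell,10\ell] \times [-10\ell,10\ell]$, since the other three cases are the same. Moving the sides of $Q$ slightly, we may assume that they are transversal to the sides of the tiles.

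Let $N$ be a large integer, put $\rho=\ell/(20N)$, and assume that $\ell$ is so large that $\rho \geq 100$. Let $b_j=4\ell+20\rho j$ for $0 \leq j \leq N$. Fix a tile side which crosses the left side of $Q$, and explore the interface $\sigma$ that enters $Q$ along it, if there is one. Let $t_j$ be the first time at which $\sigma$ reaches the line $\{\re = b_j\}$. We set $t_j=\infty$ if $\sigma$ does not exist or leaves $Q$ first.

\emph{Step 1: Circuits around the tip.} Suppose that $t_j<\infty$ and let $w=\sigma(t_j)$. Call a tile \emph{revealed} if $\sigma|_{[0,t_j]}$ runs along one of its sides. The revealed black tiles are on the left of $\sigma$ and the revealed white tiles are on its right. Let
\[ \CO = \{ \re > 2\ell \} \setminus \sigma([0,t_j]). \]
Consider a circuit of tiles which surrounds $w$ and stays within distance $6\rho$ of it, drawn through the centers of the tiles. Assume that all of its unrevealed tiles are white. The circuit separates $w$ from $\infty$ and does not meet the line $\{\re=2\ell\}$. It therefore has an arc which is a crosscut of $\CO$ from the right side of $\sigma$ to the left side.

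Follow this arc from its right end until it first reaches a black point. This point is in a revealed black tile, inside which we can continue to the left side of $\sigma$. We obtain a crosscut of $\CO$ which joins the two sides of $\sigma$, stays within distance $2$ of the circuit, and is white except in one revealed tile. In the same way, a circuit whose unrevealed tiles are all black yields a crosscut which is black from the left side of $\sigma$ until it reaches a revealed white tile, where it ends. Every crosscut joining the two sides of $\sigma$ separates $w$ from $\infty$ in $\CO$.

\emph{Step 2: Creating a bubble.} Let $E_j$ be the event that $t_j<\infty$ and that there exist:
\begin{enumerate}[(a)]
\item a circuit around $w$ in $A(w;5\rho,6\rho)$ whose unrevealed tiles are white;
\item a circuit around $w$ in $A(w;\rho,2\rho)$ whose unrevealed tiles are black;
\item a black left to right crossing $\gamma$ of $w+[\rho/4,3\rho] \times [-\rho/10,\rho/10]$, and a black circuit $\Gamma$ around $w+3\rho$ in $A(w+3\rho;\rho/4,\rho/2)$.
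\end{enumerate}
We claim that on $E_j$ the inside of $\Gamma$ is connected to $\sigma$ in $S(0,12\ell) \setminus \Pi(0,\ell)$.

Let $\beta$ be the crosscut obtained from (a), and let $V$ be the bounded component of $\CO \setminus \beta$. Then $V \subseteq S(0,11\ell)$. Also $V$ contains the component of $\CO \cap B(w,4\rho)$ which lies to the right of $w$, and so it contains $\gamma$, $\Gamma$, and the inside of $\Gamma$. An open path can meet $\partial V \subseteq \beta \cup \sigma$ only in the single black tile on $\beta$, and a simple path visits this tile at most once. A simple open path with both endpoints outside $S(0,12\ell)$ therefore meets $V$ only in this tile, which is disjoint from $B(w,4\rho)$.

Now let $\beta'$ be the crosscut obtained from (b). Extend $\gamma$ by a line segment to $w$ and by a horizontal ray to $\infty$. The crosscut $\beta'$ must meet the resulting path. It can do so only on $\gamma$, where no tile is revealed, and thus only in its own black part. Since $\gamma$ meets $\Gamma$, there is a black curve from $\sigma$ to $\Gamma$ in $V \cap B(w,4\rho)$.

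By the above, no open path in the definition of $\Pi(0,\ell)$ meets this curve, $\Gamma$, or the inside of $\Gamma$. The dual paths in that definition are white and have their endpoints outside $\Gamma$, so they do not meet these sets either. This proves the claim. The inside of $\Gamma$ contains a disk of radius $\rho/5=\ell/(100N)$.

\emph{Step 3: Iteration.} Let $\CG_j$ be generated by the exploration up to time $t_j$ and by the colors of the tiles centered in $\{\re \leq b_j-10\rho\}$. Then $E_0,\ldots,E_{j-1}$ are $\CG_j$-measurable. Given $\CG_j$, the unrevealed tiles which meet $B(w,7\rho)$ have their original law. The events in (b) and (c) are increasing in the set of black tiles, and the event in (a) depends on different tiles. By RSW and FKG there is thus $q>0$, independent of $N$ and $\ell$, such that $\p[E_j \mid \CG_j] \geq q$ on $\{t_j<\infty\}$. Consequently
\[ \p[t_N<\infty \text{ and none of } E_1,\ldots,E_N \text{ occurs}] \leq (1-q)^N \p[t_0<\infty]. \]
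We now sum over the starting side. The sum of $\p[t_0<\infty]$ is the expected number of left to right crossings of $[2\ell,4\ell] \times [-10\ell,10\ell]$ by oriented interfaces. Distinct such crossings have disjoint black crossings on their left, so this expectation is bounded by RSW and BK. The property in the lemma therefore fails with probability at most $C(1-q)^N$ when $a_0=1/(100N)$. We choose $N$ so that this is at most $\theta/2$.
\end{proof}

\subsection{Filling a ball}
\label{subsec:fill}

\begin{lemma}
\label{lem:fill}
There exist $a>0$ and $n_0 \geq 1$ such that for $n \geq n_0$ and $z \in \CC$ there is an event $F(z,n)$ with the following properties. It is determined by the labels in $B(z,50n)$ and has probability at least $1-\theta$. On $F(z,n)$, whenever $c_i \subseteq B(z,2n)$ and $c_j \cap B(z,13n)=\emptyset$, the region $\Omega_{ij}$ contains a disk of radius $an$ inside $B(z,9n)$.
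\end{lemma}

\begin{proof}
\emph{Step 1: Choice of scales.} By \eqref{eqn:H} we can fix $K_1$ such that $\p[H_m(z,n)] \geq 1-\theta/2$ when $m=n/K_1$. Let $\ell=n/K_2$, with $K_2 \geq 100$ to be chosen. Call $y \in \ell\Z^2$ good if the event of Lemma~\ref{lem:bubble} occurs at $y$ and $B(y,21\ell)$ contains no $(m,\ell)$-sensitive site. This is determined by the labels in $B(y,50\ell)$. If $K_2$ is large and $n$ is large in terms of $K_2$, then it has probability at least $1-\theta$, by Lemma~\ref{lem:bubble} and \eqref{eqn:sensitive}.

Let $F(z,n)$ be the event that $H_m(z,n)$ occurs and that every connected subset of $A(z;7n,8n)$ which meets both boundary circles passes within distance $\ell$ of a good point. We apply Lemma~\ref{lem:peierls} with the grid $\ell\Z^2$ and $R=10n$, and get $\p[F(z,n)] \geq 1-\theta/2-Ce^{-cK_2}$. We fix $K_2$ so that this is at least $1-\theta$, and then fix $n_0$. Set $a=a_0/K_2$.

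\emph{Step 2: A good box between the two boundaries.} Assume that $F(z,n)$ occurs and let $i,j$ be as in the statement. Write $\Omega=\Omega_{ij}$, $P=T[x_i,x_j]$, and $D=T^*[f_i,f_j]$. Then $\Omega$ is a topological rectangle with sides $c_i,P,c_j,D$. The closed set
\[ Z=\{ w \in \Omega : \dist(w,P)=\dist(w,D) \} \]
meets every path in $\Omega$ from $P$ to $D$. It therefore contains a continuum which joins $c_i$ to $c_j$, and hence a continuum which crosses $A(z;7n,8n)$. So there exist $w \in Z \cap A(z;7n,8n)$ and a good point $y$ with $|w-y| \leq \ell$.

We have $B(y,22\ell) \subseteq A(z;6n,9n)$, and $c_i$ and $c_j$ are at distance at least $4n$ from this disk. Lemma~\ref{lem:critical} applies to $P$ and $D$. It shows that within $S=S(y,12\ell)$ the path $P$ is black, the path $D$ is white, and
\begin{equation}
\label{eqn:boundary_in_pi}
\partial \Omega \cap S \subseteq \Pi(y,\ell).
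\end{equation}

\emph{Step 3: Finding the disk.} Let $d=\dist(w,P)=\dist(w,D)$. If $d \geq a_0\ell$, then $B(w,a_0\ell) \subseteq \Omega$ and we are done. Otherwise two radii of $B(w,d)$ form a curve $\chi$ from $P$ to $D$ in $\Omega \cap S(y,2\ell)$.

Consider the components of $P \cap S$ and $D \cap S$ which contain the ends of $\chi$. They have different colors, so some component $\sigma$ of the intersection of the interfaces with $S$ separates them in $S$. Since both of them reach $\partial S$, the curve $\sigma$ is not a loop and has its ends on $\partial S$. It meets $\chi$ and avoids $\partial\Omega$, so $\sigma \subseteq \Omega$.

Following $\sigma$ forward from a point of $\chi$, we obtain an oriented arc from $S(y,2\ell)$ to $\partial S(y,10\ell)$. As $y$ is good, the component of $S \setminus \Pi(y,\ell)$ containing this arc contains a disk of radius $a_0\ell=an$. By \eqref{eqn:boundary_in_pi} this component lies in $\Omega$.
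\end{proof}

\section{Compactness: proof of Theorem~\ref{thm:tight}}
\label{sec:tight}

\subsection{Tightness of the laws}

The main result of this section is the following estimate, which is uniform in the mesh.

\begin{proposition}
\label{prop:area}
There are constants $c,C>0$ such that the following holds for all $\delta,R>0$, $u \geq 1$, and $z \in \CC$. With probability at least $1-Ce^{-cu}$, every segment $\eta_\delta([s,t])$ which meets $B(z,R)$ and has diameter at least $R$ satisfies $t-s>R^2/u$.
\end{proposition}

We first deduce the theorem, in the same way that \cite[Proposition~5.1]{am} is deduced from the ball-filling estimate there.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Fix $t_0>0$. By Proposition~\ref{prop:area} with $z=0$ and $u=R^2/(2t_0)$, the probability that $\eta_\delta([-t_0,t_0]) \subseteq B(0,2R)$ tends to $1$ as $R \to \infty$, uniformly in $\delta \leq 1$. For $k \geq 1$, cover $B(0,2R)$ by $CR^2 4^k$ disks of radius $2^{-k}$ and apply the proposition to each of them with $u=Kk$. Outside an event of probability at most
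\[ CR^2 \sum_{k \geq 1} 4^k e^{-cKk}, \]
for every $k \geq 1$ each segment in $B(0,2R)$ of duration at most $4^{-k}/(Kk)$ has diameter less than $2^{-k}$. The sum tends to $0$ as $K \to \infty$. Tightness follows from the Arzel\`a--Ascoli theorem.

Next let $M_\delta(R)=\sup\{ |t| : |\eta_\delta(t)| \leq R \}$. If there is a fence around $0$ in $A(0;R+10,R')$, then $M_\delta(R) \leq \pi (R')^2+1$ by Lemma~\ref{lem:fence}(i). Thus \eqref{eqn:fence} shows that $M_\delta(R)$ is tight in $\delta \leq 1$. Let $\eta$ be a limit along a sequence $\delta_k \to 0$, and write $\eta_k=\eta_{\delta_k}$ and $M_k=M_{\delta_k}$. Passing to a subsequence and using the Skorokhod representation theorem, we may assume that a.s.
\begin{equation}
\label{eqn:coupling}
\eta_k \to \eta \text{ locally uniformly} \quad\text{and}\quad \sup_k M_k(R)<\infty \text{ for all } R.
\end{equation}
It follows that $\eta(0)=0$ and that $|\eta(t)| \to \infty$ as $|t| \to \infty$. The time which $\eta_k$ spends in each triangle equals its area. Hence for continuous compactly supported $\phi$,
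\[ \int_\R \phi(\eta(t))\,dt = \lim_{k \to \infty} \int_\R \phi(\eta_k(t))\,dt = \int_\CC \phi \, d\Leb . \]
That is, $\eta$ pushes Lebesgue measure on $\R$ forward to Lebesgue measure on $\CC$. Its range is closed and dense, so it is all of $\CC$.

Fix $x \in \CC$ and $0<2\ep<r$. By Lemma~\ref{lem:fence}(i) and \eqref{eqn:fence}, for large $k$ the probability that $\eta_k$ visits $B(x,\ep)$ at two times more than $4r^2$ apart is at most $C(\ep/r)^c$. This event is open, so the bound passes to $\eta$. Letting $\ep \to 0$ and then $r \to 0$, we see that $x$ is a.s.\ visited exactly once. By Fubini's theorem, a.s.\ almost every point is visited exactly once. Since $\eta$ preserves measure, we conclude that $\Leb(\eta([s,t]))=t-s$ for all $s<t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:area}}

By scaling we may take $\delta=1$. Let $\Lambda$ be a large constant and put $n=\Lambda R/u$. By adjusting $C$ we may assume that $u \geq 100\Lambda$, so that $R \geq 100n$. We may also assume that $n_0 \geq 10$.

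Suppose first that $n \geq n_0$. We apply Lemma~\ref{lem:peierls} to the events $F(y,n)$ for $y \in n\Z^2$. Outside an event of probability $Ce^{-cu/\Lambda}$, every segment as in the proposition passes within distance $n$ of at least $cR/n$ points $y$ for which $F(y,n)$ occurs and whose mutual distances exceed $200n$. Since its diameter is at least $100n$, for each such $y$ the segment crosses a corner in $B(y,2n)$ and a corner outside $B(y,13n)$. By Lemma~\ref{lem:fill}, the triangles which it traverses cover a disk of radius $an$ in $B(y,9n)$. These disks are disjoint, so
\[ t-s \geq \frac{cR}{n} \, \pi a^2 n^2 = c\pi a^2 \Lambda \frac{R^2}{u}. \]
This exceeds $R^2/u$ if $\Lambda$ is large.

Suppose now that $n<n_0$, so that $R<n_0u/\Lambda$. The speed of $\eta_1$ is at most a constant $C_0$. Every segment of diameter at least $R$ thus has
\[ t-s \geq \frac{R}{C_0} > \frac{\Lambda}{C_0n_0} \, \frac{R^2}{u}, \]
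which again exceeds $R^2/u$ if $\Lambda$ is large. \qed

\section{Uniqueness of the limit: proof of Theorem~\ref{thm:conv}}
\label{sec:unique}

Space-filling $\SLE$ is constructed from the order in which it visits points, and this order is read off from the way that branches merge \cite{ms}. We proceed in the same spirit. The side on which two branches merge is not a continuous function of the branches, so we first express it through winding angles.

For a curve $\gamma$ in $\CC \setminus \{w\}$, let $\ang(\gamma,w)$ be the total change of $\arg(\gamma-w)$ along $\gamma$. We say that the Peano curve visits a vertex when it crosses a corner at that vertex.

\begin{lemma}
\label{lem:tripod}
Let $x,y,w$ be vertices, none of which lies on the tree path between the other two. Then
\[ \Theta = \ang(T[x,y],w)+\ang(T[y,w],x)+\ang(T[w,x],y) \]
equals $\pi$ if the Peano curve visits $x,y,w$ in this cyclic order, and equals $-\pi$ otherwise.
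\end{lemma}

\begin{proof}
The three paths form a tripod with leaves $x,y,w$. The Peano curve has $T$ on its left, so it visits the leaves in the counterclockwise order of the legs at the center of the tripod. The quantity $\Theta$ is defined for every embedded polygonal tripod and changes continuously under isotopies. Moreover $e^{i\Theta}=-1$, because
\[ \frac{y-w}{x-w} \cdot \frac{w-x}{y-x} \cdot \frac{x-y}{w-y}=-1. \]
So $\Theta$ is an isotopy invariant. Shrink each leg along itself to its first edge, and then rotate the legs until they meet at equal angles. Each of the three terms is now $\pi/3$ if the order is counterclockwise and $-\pi/3$ if it is clockwise.
\end{proof}

Let $\CT$ be a compact set of curves, and suppose that it contains curves whose endpoints are arbitrarily close to $x$ and $y$. We write $\vartheta(x,y;w)$ for the limit of $\ang(\gamma,w)$ as the endpoints of $\gamma \in \CT$ tend to $x$ and $y$, when this limit exists. Call a random pair $(\CT,\eta)$ \emph{compatible} if the following hold.
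\begin{enumerate}
\item[(C1)] A.s.\ $\eta \colon \R \to \CC$ is continuous and measure preserving, and $\eta(0)=0$. Each fixed $x \in \CC$ is a.s.\ visited at a unique time $t_x$.
\item[(C2)] For fixed distinct $x,y,w \in \CC$, a.s.\ the sum
\[ \vartheta(x,y;w)+\vartheta(y,w;x)+\vartheta(w,x;y) \]
is defined, and it equals $\pi$ if and only if $t_x,t_y,t_w$ are in increasing cyclic order.
\end{enumerate}

\begin{lemma}
\label{lem:compatible}
Every limit in law of $(\CT_\delta,\eta_\delta)$ along a sequence $\delta_k \to 0$ is compatible.
\end{lemma}

\begin{proof}
Property (C1) was proved in Section~\ref{sec:tight}. For (C2) we work in a coupling in which \eqref{eqn:coupling} holds and $\CT_k := \CT_{\delta_k} \to \CT$ a.s. Let $T_k$ be the rescaled tree, and let $x_k,y_k,w_k$ be vertices closest to $x,y,w$.

Fix $r_0$ small compared to the distances between $x$, $y$, and $w$. By Lemma~\ref{lem:fence} and \eqref{eqn:fence}, the probability that some path of $\CT_k$ from $B(x,r_0)$ to $B(y,r_0)$ enters $B(w,\ep)$ or $\{|\cdot|>1/\ep\}$ tends to $0$ as $k \to \infty$ and then $\ep \to 0$. This event is open in the Hausdorff topology. So there a.s.\ exists $\ep>0$ such that no path of $\CT$ between these disks enters either set. For large $k$, all paths of $\CT_k$ from $B(x,r_0/2)$ to $B(y,r_0/2)$ then lie in $B(0,2/\ep) \setminus B(w,\ep/2)$. On curves in this set, $\ang(\gamma,w')$ is a uniformly continuous function of $\gamma$ and of $w' \in B(w,\ep/4)$.

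Since $x$ is visited only at time $t_x$, \eqref{eqn:coupling} implies that all visits of $\eta_k$ to $B(x,r)$ occur at times $t_x+o(1)$ as $k \to \infty$ and then $r \to 0$. The tree path between two vertices is within distance $\delta_k$ of the part of $\eta_k$ between visits to them. Hence all paths in $T_k$ with both endpoints in $B(x,r)$ have diameter $o(1)$ in the same limit. The same is true at $y$.

For vertices $x' \in B(x,r)$ and $y' \in B(y,r)$, the path $T_k[x',y']$ is obtained from the concatenation of $T_k[x',x_k]$, $T_k[x_k,y_k]$, and $T_k[y_k,y']$ by removing backtracks. This does not change the angle, so uniformly in $x'$ and $y'$,
\[ \ang(T_k[x',y'],w) = \ang(T_k[x_k,y_k],w_k)+o(1). \]
Each path of $\CT$ from $B(x,r)$ to $B(y,r)$ is a limit of such paths. Conversely, $T_k[x_k,y_k]$ is at distance $o(1)$ from a path of $\CT$. It follows that $\vartheta(x,y;w)$ exists and equals $\lim_k \ang(T_k[x_k,y_k],w_k)$.

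We apply this to the three cyclic permutations of $(x,y,w)$. For large $k$ the hypothesis of Lemma~\ref{lem:tripod} holds for $x_k,y_k,w_k$, and the times at which these vertices are visited converge to the distinct times $t_x,t_y,t_w$. This gives (C2).
\end{proof}

\begin{lemma}
\label{lem:unique}
If $(\CT,\eta)$ and $(\CT,\eta')$ are compatible pairs on the same probability space, then $\eta=\eta'$ a.s.
\end{lemma}

\begin{proof}
Write $t_x$ and $t_x'$ for the visiting times of the two curves. Fix distinct $x,y$ and let $w \to \infty$ along the positive integers. By continuity $|t_w| \to \infty$. So for large $w$, the times $t_x,t_y,t_w$ are in increasing cyclic order if and only if $t_x<t_y$. The same holds for $\eta'$. By (C2), a.s.\ we have $t_x<t_y$ if and only if $t_x'<t_y'$.

By Fubini's theorem this equivalence a.s.\ holds for almost every pair $(x,y)$, and also for almost every pair of the form $(x,0)$. By (C1), for almost every $x$,
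\[ t_x = \Leb\{ y : t_0<t_y<t_x \} - \Leb\{ y : t_x<t_y<t_0 \}, \]
and similarly for $t_x'$. Hence $t_x=t_x'$ for almost every $x$. As $\eta$ preserves measure, $\eta(t)=\eta'(t)$ for almost every $t$, and so for every $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Consider a sequence of meshes along which $\CT_\delta$ converges in law to $\CT$. By Theorem~\ref{thm:tight} the pairs $(\CT_\delta,\eta_\delta)$ are tight along this sequence. Take two subsequential limits, possibly equal, and couple them so that they have the same $\CT$ and so that the two curves are conditionally independent given $\CT$. By Lemmas~\ref{lem:compatible} and~\ref{lem:unique} the curves coincide. Thus the limit is unique and $\eta$ is a measurable function of $\CT$. On $\TT$ the whole family $\CT_\delta$ converges by \cite[Theorem~1.1]{gps}, and so the whole family of pairs converges.

It remains to prove the invariance properties on $\TT$. For fixed $\lambda \neq 0$ and $x \in \CC$, the pairs
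\[ \big(\lambda\CT, \lambda\eta(\cdot/|\lambda|^2)\big) \quad\text{and}\quad \big(\CT-x,\eta(t_x+\cdot)-x\big) \]
are compatible, and their first coordinates have the law of $\CT$. By Lemma~\ref{lem:unique} and the coupling just described, both pairs have the law of $(\CT,\eta)$.

For the stationarity of the increments we use the argument of \cite[Section~2.2]{hs}. Fix $t \in \R$ and let $X$ be uniform in $B(0,R)$ and independent of $\eta$. Given $\eta$, the time $t_X$ is uniform in $\eta^{-1}(B(0,R))$. The total variation distance between the conditional laws of $t_X$ and $t_X+t$ is therefore $\p[\eta(t_X+t) \notin B(0,R) \mid \eta]$. Its expectation tends to $0$ as $R \to \infty$, because $\eta(t_X+t)-X$ is independent of $X$ and has the law of $\eta(t)$. The curve recentered at time $t_X$ has the law of $\eta$, and the curve recentered at time $t_X+t$ has the law of $\eta(t+\cdot)-\eta(t)$. These two laws must thus be equal.
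\end{proof}

\section{Modulus of continuity: proof of Theorem~\ref{thm:modulus}}
\label{sec:modulus}

We work in the coupling \eqref{eqn:coupling}.

\emph{Step 1: Upper bound.} Consider the event that some segment meets $B(z,R)$, has diameter greater than $R$, and has duration less than $R^2/u$. It is open, so by Proposition~\ref{prop:area} its probability for $\eta$ is at most $Ce^{-cu}$. Cover $B(0,j)$ by $Cj^2 4^j$ disks of radius $2^{-j}$, and take $u=Kj$ with $K$ a large constant. By the Borel--Cantelli lemma, a.s.\ for all large $j$ each segment of $\eta$ in $B(0,j)$ of duration less than $4^{-j}/(Kj)$ has diameter at most $2^{-j}$.

Given a small $h$, take the largest $j$ with $h<4^{-j}/(Kj)$. Then
\[ 4^{-j} \leq 4K(j+1)h \leq Ch\log(1/h). \]
Since $\eta(I)$ is bounded, this gives the upper bound.

\emph{Step 2: Lower bound.} Fix a closed disk $\mathcal{D}$. For small $r$, place in $\mathcal{D}$ at least $c_{\mathcal{D}} r^{-2}$ line segments of length $r$ whose $r$-neighborhoods are disjoint and contained in $\mathcal{D}$. Let $u=c_1\log(1/r)$. By \eqref{eqn:thin_fence} we can choose $c_1$, depending only on the lattice, so that for large $k$ each line segment has probability at least $r$ of being surrounded by a fence in its $(r/u)$-neighborhood. These events are independent. So at least one of them occurs with probability at least $1-\exp(-c_{\mathcal{D}}/r)$.

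On this event we apply Lemma~\ref{lem:fence}(i) to corners at the two ends of the line segment. The region between them has area at most $6r^2/u$. Hence there are times $s,t$ with
\begin{equation}
\label{eqn:fast}
\eta_k(s),\eta_k(t) \in \mathcal{D}, \qquad |\eta_k(t)-\eta_k(s)| \geq \frac r2, \qquad |t-s| \leq h_r := \frac{6r^2}{c_1\log(1/r)}.
\end{equation}
With probability at least $1-\exp(-c_{\mathcal{D}}/r)$ such times exist for infinitely many $k$. They are bounded by \eqref{eqn:coupling}, so \eqref{eqn:fast} then also holds for $\eta$. By the Borel--Cantelli lemma, it a.s.\ holds for $\eta$ with $r=2^{-j}$ for all large $j$. This is true simultaneously for all disks $\mathcal{D}$ with rational center and radius. For small $r$ we have $r/2 \geq c\sqrt{h_r\log(1/h_r)}$, with $c$ depending only on $c_1$.

Finally, let $I$ be a compact interval of positive length. Since $\eta(I)$ has positive area, there is a point $x$ which is visited only once, at a time in the interior of $I$. As $\eta$ is continuous and tends to $\infty$ in both directions, $\eta^{-1}(\mathcal{D}) \subseteq I$ for every sufficiently small disk $\mathcal{D}$ containing $x$. The lower bound follows. \qed

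\end{document}
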